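\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\def\co{\colon\thinspace}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\tb}{{\tt tb}}
\newcommand{\rot}{{\tt rot}}
\newcommand{\xist}{\xi_{\mathrm{st}}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\begin{document}

\title{Kirby calculus for contact manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Kirby theorem for contact surgery presentations in every
dimension $2n-1\geq 3$. Two presentations of a contact manifold are
related by handle slides and cancellations precisely when their Chern
numbers agree. This condition is removed by $p(n)$ blow-up moves, where
$p(n)$ is the number of partitions of~$n$. In dimension three we obtain
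first Kirby moves that are valid in all contact manifolds.
\end{abstract}

\maketitle

\section{Introduction}
By Kirby's theorem~\cite{kirb78}, two framed links describe the same
$3$-manifold if and only if they are related by handle slides and by
adding or removing split unknots with framing~$\pm 1$. Ding and Geiges
showed that every contact $3$-manifold is described by a Legendrian link
with coefficients~$\pm 1$~\cite{dige04}. In~\cite{dige09} they found the
contact version of the handle slide, but a first Kirby move only for
overtwisted manifolds. A complete set of moves was recently obtained by
Kegel, Stenhede and V\'ertesi~\cite{ksv26}, who add a lantern move and
a chain move. Their proof follows an approach of Avdek~\cite{avde13} and
rests on the Giroux correspondence and on Gervais's presentation of the
mapping class group~\cite{gerv96}. In higher dimensions, surgery
presentations exist by work of Conway and Etnyre~\cite{coet20} and of
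Lazarev~\cite{laza20}, but we know of no theorem that relates two
presentations of the same manifold.

Here we prove such a theorem in every dimension $2n-1\geq 3$, and we
determine exactly what handle slides and cancellations preserve.
Two presentations of a contact manifold glue up to a closed stably
complex $2n$-manifold. We show that they are related by handle moves if
and only if all Chern numbers of that manifold vanish
(Theorems \ref{thm:three} and~\ref{thm:higher}). In other words, the
fundamental group of the category of Weinstein cobordisms is the complex
bordism group $\Omega^U_{2n}\cong\Z^{p(n)}$. A complete calculus is then
obtained by allowing $p(n)$ fixed presentations of the standard sphere
to be inserted in a Darboux ball, and fewer will not do.

In dimension three the statement is quite concrete. Up to the handle
slides of~\cite{dige09} and cancelling pairs, a contact surgery diagram
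is determined by the contact manifold it describes, the signature of its
linking matrix, and the number of $(-1)$-components minus the number of
$(+1)$-components. Two split diagrams take the place of Kirby's two
unknots. The proof is independent of~\cite{ksv26}; open books are used
only to make these two diagrams explicit.

The method is to conjugate a presentation by surgeries that make a small
ball overtwisted. The $h$-principles then reduce the problem to topology,
where we appeal to Kirby's theorem for $n=2$ and to a theorem of Galatius
and Randal-Williams~\cite{gara17} for $n\geq 3$. The detour through
overtwisted manifolds has been used before to prove the existence of
surgery presentations and cobordisms
\cite{dige04,etho02,cmp19,coet20,laza20}; here it serves to prove
uniqueness.

Our references for background are \cite{geig08} and~\cite{ciel12}.
Contact manifolds are closed, connected and cooriented, and
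contactomorphisms preserve the coorientation. We write $S$ for
$(S^{2n-1},\xist)$.

\section{Surgery presentations and handle moves}
\label{section:groupoid}
We begin by arranging surgery presentations into a groupoid~$\G$, whose
objects are the contact manifolds of dimension $2n-1$. Products of arrows
are read from right to left.

Suppose first that $n=2$. A {\em diagram\/} in $Y$ is a Legendrian link
$D$ whose components carry coefficients~$\pm 1$, and $Y(D)$ denotes the
result of contact surgery along it. The {\em handle moves\/} are the
following.
\begin{itemize}
\item[(H1)] Move a sublink of $D$ by a Legendrian isotopy in the manifold
obtained by surgery along the remaining components.
\item[(H2)] Add or remove a cancelling pair, i.e.\ a Legendrian knot and
its push-off with opposite coefficients, see \cite[Prop.~6.4.5]{geig08}.
\end{itemize}
As explained in the last paragraph of~\cite{dige09}, a move (H1) is a
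sequence of Legendrian isotopies of the link and of the second Kirby
moves described in \cite[Prop.~1]{dige09}. Each handle move induces a
contactomorphism of the surgered manifolds.

A {\em presentation\/} from $Y_0$ to $Y_1$ is a diagram $D$ in $Y_0$
together with a contactomorphism $Y_0(D)\to Y_1$. An arrow of $\G$ is a
presentation up to handle moves and contact isotopy. To compose two
presentations, push the second diagram off the surgery tori of the first.
Any two ways of doing this differ by~(H1). A move on either diagram gives
a move on the union, since an isotopy of part of the first diagram extends
to a contact isotopy that carries the second one along. By (H2) all arrows
are invertible.

Let $\chi(D)$ be the number of $(-1)$-components minus the number of
$(+1)$-components, and let $\sigma(D)$ be the signature of the trace of
the surgery. For a diagram in $S$ this is the signature of the linking
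matrix. Both numbers are additive under composition, the second by Novikov
additivity. Both are preserved by (H1), and both vanish on a cancelling
pair, whose trace is the double of a cobordism. So they are defined on
arrows.

Now let $n\geq 3$. A {\em presentation\/} from $Y_0$ to $Y_1$ is a finite
chain of contact manifolds, starting with $Y_0$ and ending with~$Y_1$, in
which neighbours are joined by a Weinstein cobordism that points either
forwards or backwards. Thus, one performs contact surgeries along
isotropic spheres and the inverses of such surgeries. The identifications
of the ends are part of the data, so contactomorphisms appear as
cylinders. The {\em handle moves\/} are these.
\begin{itemize}
\item[(H1)] Change one of the cobordisms by a Weinstein homotopy, carrying
along the identifications of the ends by Gray stability. Glue two
consecutive cobordisms that point the same way, or undo such a gluing.
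\item[(H2)] Insert or delete a trivial cylinder, or a cobordism next to
its own reverse.
\end{itemize}
A generic Weinstein homotopy consists of isotopies of attaching spheres,
handle slides, and births and deaths of cancelling handle pairs.
Again the arrows of $\G$ are presentations up to handle moves. So $\G$ is
the category of Weinstein cobordisms with all morphisms inverted.

Given a presentation from $Y$ to itself, glue its cobordisms cyclically.
Those pointing backwards receive the opposite orientation and stable
complex structure. The result is a closed stably complex manifold. Its
bordism class is unchanged by handle moves, because the double of a
cobordism is bordant to a cylinder relative to the boundary. We obtain
homomorphisms
\[ \kappa\co\G(Y,Y)\longrightarrow\Omega^U_{2n}, \]
and these are compatible with conjugation by arrows.

In all dimensions, a {\em presentation of\/} $Y$ is a presentation from
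$S$ to~$Y$. We shall use three general facts.
\begin{itemize}
\item[(G1)] A contactomorphism defines an arrow, which depends only on its
contact isotopy class. Surgeries performed in disjoint regions commute.
\item[(G2)] Any two objects are joined by an arrow, see \cite{dige04} for
$n=2$ and \cite[Thm.~1.8]{laza20} for $n\geq 3$.
\item[(G3)] Every arrow can be written as $W_1^{-1}W_0$, where $W_0,W_1$
are Legendrian surgeries ($n=2$) or Weinstein cobordisms ($n\geq 3$).
\end{itemize}
For (G3) with $n=2$, perform the $(-1)$-surgeries first. For $n\geq 3$
use \cite[Thm.~1.1]{laza20}: two Weinstein cobordisms with the same
negative end can be extended to Weinstein homotopic ones. This allows
one to move every backward step past the forward steps that follow it.

\section{Surgeries inside a Darboux ball}
\label{section:patch}
Regard $(\R^{2n-1},\xist)$ as the complement of a point $\infty$ in~$S$.
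By a {\em patch\/} we mean a contact structure $\zeta$ on $S^{2n-1}$ that
coincides with $\xist$ near~$\infty$.

Any presentation leaves some small ball unaffected. For $n=2$ this is
clear. For $n\geq 3$, the Liouville flow of a Weinstein cobordism
identifies open dense subsets of its two ends, so a neighbourhood of a
generic point survives the whole chain. Moreover, any two contact
embeddings of a standard ball differ by an ambient contact isotopy
\cite[Thms.\ 2.6.7 and 2.6.12]{geig08}.

By (G2) and these observations, for every patch $\zeta$ there is a
presentation $c$ from $(S^{2n-1},\zeta)$ to $S$ that takes place inside a
large ball $B\subset\R^{2n-1}$ and is the identity outside. Let
$j\co (B,\xist)\to Y$ be a contact embedding; such embeddings exist thanks
to the contact dilations. Replacing $\xist$ by $\zeta$ on $j(B)$ gives a
contact manifold $Y^{\zeta}$ with the same underlying manifold as~$Y$, and
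performing $c$ there gives an arrow $c_j\co Y^{\zeta}\to Y$.

\begin{prop}
\label{prop:natural}
Let $w$ be a presentation from $Y_0$ to $Y_1$, and let $j_0,j_1$ be
contact embeddings of $B$ into $Y_0,Y_1$. After composing $w$ on both
sides with contactomorphisms isotopic to the identity, we may assume that
it does not affect $j_0(B)$ and carries $j_0$ to~$j_1$. The same surgeries
then define a presentation $w^{\zeta}$ from $Y_0^{\zeta}$ to
$Y_1^{\zeta}$, and
\[ w\, c_{j_0}=c_{j_1}w^{\zeta}\quad\text{in }\G. \]
\end{prop}

\begin{proof}
Choose a small copy of $B$ that is unaffected by~$w$. Move $j_0$ to this
copy by a contact isotopy of~$Y_0$, and move its image to $j_1$ by a
contact isotopy of~$Y_1$. Now $w$ and $c$ act in disjoint regions, so the
identity follows from~(G1).
\end{proof}

We fix an overtwisted patch that is homotopic to $\xist$ as an almost
contact structure, relative to a neighbourhood of~$\infty$
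\cite{elia89,bem15}, and enlarge $B$ so that it contains the support of
such a homotopy. For this patch we write $Y^{\flat}$ and $w^{\flat}$ in
place of $Y^{\zeta}$ and~$w^{\zeta}$.

\section{Loops of contact structures}
\label{section:loops}
A path of contact structures on a closed manifold determines, by Gray
stability, a contactomorphism between its endpoints. Up to contact isotopy
this depends only on the homotopy class of the path. The aim of this
section is to show that many contactomorphisms arising from loops are
trivial in~$\G$.

We use the $h$-principle of Eliashberg~\cite{elia89} and of Borman,
Eliashberg and Murphy \cite[Thm.~1.2]{bem15}: if an overtwisted disc is
fixed, the inclusion of the space of contact structures into that of
almost contact structures is a weak homotopy equivalence.

\begin{prop}
\label{prop:loop}
Let $\xi_t$ be a loop of contact structures on $Y$ that is null-homotopic
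as a loop of almost contact structures. Then its contactomorphism $\psi$
is the identity in~$\G$.
\end{prop}

\begin{proof}
Pull back the null-homotopy by a family of diffeomorphisms parametrised by
the disc, so as to make it constant at one point of~$Y$. By the parametric
Darboux theorem we may then assume that both the loop and its
null-homotopy are constant on a Darboux ball~$j(B)$. These changes do not
affect the homotopy class of the loop. The Gray isotopy is now stationary
on $j(B)$, and $\psi^{\flat}$ is the contactomorphism of the
loop~$\xi_t^{\flat}$.

This loop is formally null-homotopic relative to $j(B)$, which contains an
overtwisted disc. By the $h$-principle it is null-homotopic through
contact structures, so $\psi^{\flat}$ is contact isotopic to the identity.
Proposition~\ref{prop:natural} gives $\psi c_j=c_j\psi^{\flat}=c_j$, and
hence $\psi=1$.
\end{proof}

Overtwisted $3$-spheres do have contactomorphisms that are not isotopic to
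the identity, see~\cite{voge18}. The next result says that these, too, are
induced by handle moves.

\begin{prop}
\label{prop:sphere}
Every contactomorphism $\psi$ of a contact structure $\xi$ on $S^3$ is the
identity in~$\G$.
\end{prop}

\begin{proof}
We may assume that $\xi$ is a patch and that $\psi$ is the identity
near~$\infty$. By Cerf's theorem~\cite{cerf68} there is a smooth isotopy
$\psi_t$ from the identity to $\psi$ with compact support in~$\R^3$. Then
$\psi$ is contact isotopic to the contactomorphism of the loop
$(\psi_t)_*\xi$.

Think of $\xist$ as a left-invariant plane field on the Heisenberg
group~$\R^3$. A left-invariant frame identifies plane fields that are
standard near $\infty$ with based maps $S^3\to S^2$. So our loop has a
class in $\pi_1(\Omega^3S^2)=\pi_4(S^2)=\Z_2$. If this class is zero, we
are done by Proposition~\ref{prop:loop}.

Otherwise, let $\zeta$ be a patch with Hopf invariant~$1$. Far away from
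the supports of $\xi$ and~$\psi_t$, choose two disjoint left translates
$j,j'$ of the ball~$B$. Let $s_t$ be a contact isotopy, also supported far
away, that moves these balls by left translations and ends by exchanging
$j$ and~$j'$. Insert $\zeta$ in both balls and call the resulting contact
structure~$\xi'$. Both $\psi$ and $s_1$ preserve~$\xi'$; write $\psi'$ and
$s'$ for them as contactomorphisms of~$\xi'$. By (G1),
\[ \psi\, c_jc_{j'}=c_jc_{j'}\psi',\qquad
   s_1c_jc_{j'}=c_{j'}c_js'=c_jc_{j'}s'. \]
Since $s_1$ is contact isotopic to the identity of $(S^3,\xi)$, we have
$s'=1$ in~$\G$.

On the other hand, the loop $(s_t)_*\xi'$ represents the generator of
$\pi_4(S^2)$. Indeed, up to a constant summand it is the loop that
exchanges two copies of a map $S^3\to S^3$ of degree one, composed with the
Hopf map. The Hopf map induces an isomorphism $\pi_4(S^3)\to\pi_4(S^2)$,
and the exchange generates $\pi_4(S^3)$, cf.~\cite{sega73}: its
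Pontryagin--Thom link is the suspension of the closed $2$-braid with one
crossing and the blackboard framing, which has self-linking number~$\pm1$.

Thus $\psi's'$ is the contactomorphism of a formally null-homotopic loop.
Proposition~\ref{prop:loop} gives $\psi's'=1$. It follows that $\psi'=1$,
and so $\psi=1$.
\end{proof}

\section{Loose links in overtwisted $3$-spheres}
\label{section:loose}
In this section $n=2$. Write $\Sigma_d$ for the overtwisted $3$-sphere
whose $d_3$-invariant exceeds that of $S$ by $d\in\Z$. Then
$S^{\flat}\cong\Sigma_0$ and $\Sigma_d\#\Sigma_e\cong\Sigma_{d+e}$.

A {\em weighted link\/} $\LL$ is an oriented framed link in $S^3$ on which
surgery yields~$S^3$, together with an integer $r_i$ for each component
that has the same parity as its framing~$f_i$. A {\em realisation\/} of
$\LL$ in $\Sigma_d$ is a Legendrian link of this topological type, with
overtwisted complement, whose components satisfy $\tb=f_i+1$ and
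$\rot=r_i$. Realisations exist, since stabilisation changes $(\tb,\rot)$
by $(-1,\pm 1)$, and the connected sum with the boundary of an overtwisted
disc changes it by $(1,\pm 1)$, cf.\ \cite[Section~10]{dige09}.

Let $k$ be the number of components of~$\LL$, let $Q$ be the linking
matrix and $\sigma$ its signature, and put $q=r^{t}Q^{-1}r$. The vector
$r$ represents the first Chern class of the trace of Legendrian surgery
along a realisation. This surgery produces $\Sigma_{d+\delta}$, where
\begin{equation}
\label{eqn:delta}
\delta=\tfrac14\,(q-3\sigma-2k),
\end{equation}
see \cite{gomp98,dgs04}. It therefore defines an arrow
$\Sigma_d\to\Sigma_{d+\delta}$. By Proposition~\ref{prop:sphere}, it does
not matter how the surgered manifold is identified with
$\Sigma_{d+\delta}$.

\begin{prop}
\label{prop:weighted}
The arrow $\Sigma_0\to\Sigma_{\delta}$ defined by a realisation of a
weighted link depends only on the three integers $k$, $\sigma$ and~$q$.
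\end{prop}

\begin{proof}
(i) We first show that, for any~$d$, the arrow
$\Sigma_d\to\Sigma_{d+\delta}$ is independent of the realisation. This is
the familiar coarse classification of loose knots, cf.~\cite{elfr09}. Given
two realisations $L,L'$ in $(S^3,\xi)=\Sigma_d$, choose a diffeomorphism
$f$ isotopic to the identity that sends $L$ to $L'$ and is a
contactomorphism on a tubular neighbourhood~$\nu L$.

The first obstruction to a homotopy between $\xi$ and $f^*\xi$ relative to
$\nu L$ lies in the free abelian group $H^2(S^3,\nu L)$. Twice this class
is given by the differences of the rotation numbers, so it vanishes. The
remaining obstruction is the difference of the Hopf invariants, which
vanishes as well. Both structures are overtwisted on the complement of
$\nu L$, so they are isotopic relative to $\nu L$ by~\cite{elia89}. Hence
some contactomorphism of $\Sigma_d$ sends $L$ to~$L'$, and
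Proposition~\ref{prop:sphere} shows that the two arrows agree.

(ii) Next, the arrow is unchanged by a topological handle slide, if the
weight of the sliding component changes from $r_1$ to $r_1\pm r_2$. Start
with any realisation. After its first component has been stabilised often
enough, the slide can be performed by a Legendrian isotopy in the manifold
obtained by surgery on the other components, see \cite[Thm.~4.4]{futa97}
and the proof of \cite[Thm.~6]{dige09}. This isotopy may be taken to be
stationary near a short arc of the first component.

At that arc, form the connected sum with a further copy of~$\Sigma_0$ and
a loose Legendrian unknot in it, chosen so as to restore the values of
$\tb$ and $\rot$ that were changed by the stabilisations. The isotopy is
not disturbed. It is now a move (H1) between realisations of the two
weighted links; the new weight is as claimed because the rotation numbers
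represent the Chern class of the trace.

(iii) Call two weighted links equivalent if they have the same $\delta$
and define the same arrow $\Sigma_0\to\Sigma_{\delta}$. Realise a split
union $\LL\sqcup\LL'$ in the two summands of $\Sigma_0\#\Sigma_0$. By~(i),
its arrow is the arrow of $\LL$ in $\Sigma_0$, followed by that of $\LL'$
in $\Sigma_{\delta(\LL)}$. As arrows are invertible, $\LL_1$ and $\LL_2$
are equivalent if and only if $\LL_1\sqcup\LL'$ and $\LL_2\sqcup\LL'$ are.
So the equivalence classes form a commutative monoid with cancellation.
This embeds in an abelian group, in which we now compute.

(iv) For $\varepsilon=\pm 1$ and $r$ odd, let $e_{\varepsilon}(r)$ be the
class of the unknot with framing $\varepsilon$ and weight~$r$. Reversing
the orientation shows that $e_{\varepsilon}(r)=e_{\varepsilon}(-r)$. Let
$h(f,a)$ be the class of the Hopf link formed by an unknot $K$ with framing
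$f$ and weight~$a$, and its positive meridian $m$ with framing $0$ and
weight~$2$.

In the split union of these two links, slide $K$ over the
$\varepsilon$-framed unknot. The two curves now link once, and they can be
separated again by sliding the $\varepsilon$-framed unknot over~$m$. (This
pair of slides goes back to Wall~\cite{wall64}.) By~(ii) we obtain
\begin{equation}
\label{eqn:wall}
e_{\varepsilon}(r)-e_{\varepsilon}(r-2\varepsilon)
=h(f+\varepsilon,a+r)-h(f,a).
\end{equation}
The case $\varepsilon=r=1$ shows that $h(f,a)$ depends only on the even
number $a-f$. The case $\varepsilon=1$, $r=3$ shows that it grows by
$z:=e_{+}(3)-e_{+}(1)$ when $a-f$ grows by~$2$. So the right-hand side of
(\ref{eqn:wall}) equals $\frac12(r-\varepsilon)z$, and by induction
\[ e_{\varepsilon}(r)=e_{\varepsilon}(1)+\varepsilon\,\frac{r^2-1}{8}\,z. \]
This says that the formula
\[ [\LL]=\frac{k+\sigma}{2}\,e_+(1)+\frac{k-\sigma}{2}\,e_-(1)
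+\frac{q-\sigma}{8}\,z \]
holds for $(\pm 1)$-framed unknots. (The last coefficient is an integer
for every~$\LL$, since $r$ is characteristic for the unimodular form~$Q$.)
Both sides are additive under split union and invariant under handle
slides. By Kirby's theorem, after adding split $(\pm 1)$-framed unknots to
$\LL$ we can turn it by handle slides into a split union of such unknots.
Hence the formula holds for all~$\LL$.
\end{proof}

\section{Kirby calculus in dimension three}
\label{section:three}
We first describe the diagrams that serve as first Kirby moves. Any
compact connected oriented surface $F$ with boundary is the page of an
open book supporting $(S^3,\xist)$. Let $u=v$ be a relation between two
products of right-handed Dehn twists along homologically non-trivial curves
in~$F$. Realise the curves of the word $uv^{-1}$ as Legendrian knots on
successive pages, with coefficient $-1$ for the letters of $u$ and $+1$ for
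those of~$v$. The monodromy is unchanged, so this is a diagram of~$S$. Its
invariant $\chi$ is the difference of the lengths of $u$ and~$v$. By
Novikov additivity, $\sigma$ is the difference of the signatures of the two
Lefschetz fibrations over the disc defined by $u$ and~$v$.

Let $\beta_1$ be the diagram obtained from the lantern relation, with $u$
the product of the four boundary twists. The two fibrations are the disc
bundle over $S^2$ with Euler number $-4$ and a rational homology ball. Let
$\beta_2$ be the diagram obtained from the chain relation
$(\tau_1\tau_2\tau_3)^4=\tau_{\partial_1}\tau_{\partial_2}$ on the
two-holed torus. Here the fibrations are the Milnor fibre of
$x^2+y^4+z^4$, of signature~$-7$, and the disc bundle over $T^2$ with Euler
number~$-2$. Thus
\[ (\chi,\sigma)(\beta_1)=(1,-1),\qquad (\chi,\sigma)(\beta_2)=(10,-6). \]
These two vectors are a basis of the lattice
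\[ \Lambda=\{(\chi,\sigma)\in\Z^2\co \chi+\sigma\equiv 0 \bmod 4\}. \]

\begin{thm}
\label{thm:three}
Let $D$ and $D'$ be contact $(\pm 1)$-surgery diagrams in $(S^3,\xist)$.
\begin{itemize}
\item[(a)] The diagrams are related by Legendrian isotopies, handle slides
and cancelling pairs if and only if they describe contactomorphic
manifolds and satisfy $\chi(D)=\chi(D')$ and $\sigma(D)=\sigma(D')$. In
that case every contactomorphism $S(D)\to S(D')$ is induced, up to contact
isotopy, by a sequence of such moves.
\item[(b)] The diagrams describe contactomorphic manifolds if and only if
they are related by the moves in {\rm (a)} and by adding or removing split
copies of $\beta_1$ and~$\beta_2$. No single diagram of $S$ can replace
these two.
\end{itemize}
\end{thm}

\begin{proof}
We claim that $(\chi,\sigma)\co\G(S,S)\to\Z^2$ is injective, with image
contained in~$\Lambda$. Write $g\in\G(S,S)$ as $W_1^{-1}W_0$, with
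Legendrian surgeries $W_0,W_1$ leading from $S$ to some manifold~$Z$.
Apply Proposition~\ref{prop:natural} to $W_0$ and~$W_1$, using the same
ball in $S$ and the same ball in $Z$ both times. This shows that $g$ is
conjugate to $(W_1^{\flat})^{-1}W_0^{\flat}$.

Choose a framed link in $Z^{\flat}$ on which surgery gives~$S^3$. As in
Section~\ref{section:loose}, this can be realised as a Legendrian surgery
$V$ along a link disjoint from an overtwisted disc in the patch. The
composites $VW_0^{\flat}$ and $VW_1^{\flat}$ are then Legendrian surgeries
along realisations in $\Sigma_0$ of two weighted links. Denote the
invariants of these links by $k_i,\sigma_i,q_i$. We have
\[ k_0-k_1=\chi(g),\qquad \sigma_0-\sigma_1=\sigma(g). \]
Both surgeries yield the same contact sphere, so (\ref{eqn:delta}) gives
\[ q_0-q_1=2\chi(g)+3\sigma(g). \]
From $q_i\equiv\sigma_i$ mod~$8$ we conclude that
$\chi(g)+\sigma(g)\equiv 0$ mod~$4$. If $\chi(g)=\sigma(g)=0$, the two
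weighted links have the same invariants. Then
$VW_0^{\flat}=VW_1^{\flat}$ by Proposition~\ref{prop:weighted}, and $g=1$.
This proves the claim.

The conditions in (a) are necessary by Section~\ref{section:groupoid}. If
they hold and $\phi\co S(D)\to S(D')$ is any contactomorphism, then $\chi$
and $\sigma$ vanish on $(D')^{-1}\phi D\in\G(S,S)$. By the claim,
$\phi D=D'$ in~$\G$. This is the assertion of~(a).

For (b), a split copy of $\beta_i$ amounts to a connected sum with~$S$ and
does not change the contact manifold. Conversely, if $S(D)$ and $S(D')$
are contactomorphic, the claim shows that the invariants of $D$ and $D'$
differ by an element of~$\Lambda$. They can be made equal by adding copies
of $\beta_1,\beta_2$ to one diagram or the other, and then (a) applies.
Finally, the invariants of the diagrams of $S$ fill up~$\Lambda$, which is
not a cyclic group.
\end{proof}

\begin{rem}
The pair $(\chi,\sigma)$ identifies $\Omega^U_4$ with~$\Lambda$, so
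Theorem~\ref{thm:three} is the case $n=2$ of Theorem~\ref{thm:higher}
below. Weinstein $1$-handles add nothing new here, since they can be traded
for $(+1)$-surgeries \cite[Thm.~4]{dige09}. The same two numbers govern the
central extensions of mapping class groups in~\cite{gerv96} and Auroux's
stable classification of Lefschetz fibrations~\cite{auro05}.
\end{rem}

\section{Formally equivalent Weinstein cobordisms}
\label{section:formal}
From now on $n\geq 3$. Two Weinstein cobordisms from $Y_0$ to $Y_1$ are
called {\em formally equivalent\/} if there is a diffeomorphism between
them, relative to both ends, under which their almost complex structures
are homotopic relative to both ends. We pass freely between almost complex
structures and non-degenerate $2$-forms.

We need two results of Cieliebak and Eliashberg. Let $W$ be a cobordism of
dimension $2n\geq 6$.
\begin{itemize}
\item[(E)] Suppose that $W$ is built from $\partial_-W$ with handles of
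index at most~$n$ and carries an almost complex structure compatible with
a given contact structure on $\partial_-W$. Then this almost complex
structure is homotopic, relative to $\partial_-W$, to that of a Weinstein
structure \cite[Thm.~13.1]{ciel12}.
\item[(U)] Suppose that two flexible Weinstein structures on $W$ agree
near $\partial_-W$ and that their symplectic forms are joined by a path of
non-degenerate $2$-forms fixed there. Then they are joined by a Weinstein
homotopy fixed near $\partial_-W$ whose path of symplectic forms is
homotopic, with fixed endpoints, to the given path
\cite[Thms.\ 14.3 and~14.5]{ciel12}.
\end{itemize}

\begin{prop}
\label{prop:formal}
Formally equivalent Weinstein cobordisms $W_0,W_1$ from $Y_0$ to $Y_1$
define the same arrow in~$\G$.
\end{prop}

\begin{proof}
Fix balls $j_0,j_1$ in $Y_0,Y_1$. By Proposition~\ref{prop:natural} it
suffices to show that $W_0^{\flat}=W_1^{\flat}$ in~$\G$.

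The Liouville trajectories through $j_0(B)$ fill a strip $[0,1]\times B$
in~$W_i$, which is a piece of the symplectisation of $(B,\xist)$. The
cobordism $W_i^{\flat}$ is obtained by replacing this strip with a piece
of the symplectisation of the overtwisted patch. In each level set, the
attaching spheres are disjoint from the strip. So they have overtwisted
complement, which implies that the Legendrian ones are loose
\cite{mnps13,cmp19}. Thus $W_0^{\flat}$ and $W_1^{\flat}$ are flexible.

The fixed homotopy from the patch to $\xist$ defines almost complex
cylinders $H_0$ from $Y_0^{\flat}$ to $Y_0$ and $H_1$ from $Y_1$
to~$Y_1^{\flat}$. As an almost complex cobordism, $H_1W_iH_0$ is equivalent
to~$W_i^{\flat}$: along the strip we see the homotopy followed by its
inverse, and this can be contracted. The cylinders $H_0,H_1$ do not depend
on~$i$, so $W_0^{\flat}$ and $W_1^{\flat}$ are formally equivalent.

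Now (U) provides a Weinstein homotopy between them, fixed near the negative
end. On the positive end it induces a loop of contact structures. The
formal equivalence is constant on that end, so by the last clause of~(U)
this loop is formally null-homotopic. Hence $W_1^{\flat}=\psi W_0^{\flat}$,
where $\psi$ is the contactomorphism of such a loop, and $\psi=1$ by
Proposition~\ref{prop:loop}.
\end{proof}

\section{Kirby calculus in higher dimensions}
\label{section:higher}
The topological input of this section is the stable classification of
almost complex manifolds with boundary. It is a refinement, due to Galatius
and Randal-Williams, of Kreck's stable diffeomorphism
theorem~\cite{krec99}.

Let $W_{1,1}$ be $S^n\times S^n$ with an open disc removed, i.e.\ the
plumbing of two copies of $S^n\times D^n$. Give it the almost complex
structure induced by an immersion in $\C^n$ that embeds each of these two
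copies. This structure is admissible in the sense of~\cite{gara17}.
Starting from a connected almost contact manifold $P_0$, define almost
complex cobordisms
\[ K_i=([0,1]\times P_i)\,\natural\, W_{1,1} \]
from $P_i$ to $P_{i+1}$. Each $K_i$ consists of two $n$-handles. Let
$\mathcal N_i$ be the set of compact almost complex manifolds $X$ with
boundary $P_i$ whose classifying map $X\to BU(n)$ is $n$-connected, up to
diffeomorphism and homotopy relative to the boundary. Gluing on $K_i$
defines a map $\mathcal N_i\to\mathcal N_{i+1}$.

\begin{itemize}
\item[(GR)] If $X\in\mathcal N_0$, then the map
\[ \varinjlim\mathcal N_i\longrightarrow\Omega^U_{2n},\qquad
\mathcal N_i\ni X'\longmapsto
[X'\cup-(X\cup K_0\cup\dots\cup K_{i-1})], \]
is a bijection.
\end{itemize}

This is the statement about path components contained in
\cite[Thm.~1.5]{gara17}, for the tangential structure
$\theta\co BU(n)\to BO(2n)$. The target there is $\pi_0MT\theta$, and the
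map is the Pontryagin--Thom construction. Since $BU(n)\to BU$ is
$(2n+1)$-connected, so is the map of Thom spectra $\Sigma^{2n}MT\theta\to
MU$. This identifies $\pi_0MT\theta$ with~$\Omega^U_{2n}$.

Recall that $\Omega^U_{2n}$ is free abelian of rank~$p(n)$, and that its
elements are determined by their Chern numbers~\cite{ston68}. As in
Section~\ref{section:patch}, a presentation $\beta$ of $S$ can be localised
in a ball. It can then be inserted in a Darboux ball of any manifold in any
presentation. We call this a {\em blow-up\/} of type~$\beta$.

\begin{thm}
\label{thm:higher}
Let $Y$ be a contact manifold of dimension $2n-1\geq 5$.
\begin{itemize}
\item[(a)] The homomorphism $\kappa\co\G(Y,Y)\to\Omega^U_{2n}$ is an
isomorphism. In particular, two presentations of $Y$ are related by handle
moves if and only if the closed stably complex manifold obtained by gluing
them has vanishing Chern numbers.
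\item[(b)] There are presentations $\beta_1,\dots,\beta_{p(n)}$ of~$S$,
depending only on~$n$, such that any two presentations of $Y$ are related
by handle moves and by blow-ups and blow-downs of these types. Fewer than
$p(n)$ types do not suffice.
\end{itemize}
\end{thm}

\begin{proof}
By (G2) it is enough to prove (a) for $Y=S$.

(i) For any contact manifold $Z$ there is an almost complex cobordism $V_0$
starting at~$Z$, built with handles of index at most~$n$, such that
$V_0\to BU(n)$ is $n$-connected. This is surgery below the middle
dimension, cf.~\cite{krec99,bcs15}. Begin with $V=[0,1]\times Z$ and kill
the groups $\pi_k(BU(n),V)$ for $k=2,\dots,n$ in turn; finitely many handles
suffice at each stage.

In detail, an element of this group gives a map $S^{k-1}\to V$ and an
extension of the pulled-back complex tangent bundle over~$D^k$. The pair
$(V,\partial_+V)$ is $(n-1)$-connected, so the sphere can be moved into
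$\partial_+V$, where it is embedded by general position. The extension
trivialises $TV$ along the sphere. Since $O(2n)/O(2n-k)$ is
$(k-1)$-connected, this trivialisation comes from a framing of the normal
bundle. The almost complex structure extends in the prescribed way over the
$k$-handle attached with that framing.

(ii) We now show that $\kappa$ is injective. Let $g=W_1^{-1}W_0$ with
Weinstein cobordisms $W_0,W_1$ from $S$ to~$Z$, and assume that
$\kappa(g)=0$. With $V_0$ as in~(i), put
\[ X_i=D^{2n}\cup W_i\cup V_0,\qquad i=0,1. \]
The manifold $X_i$ is obtained from $V_0$ by attaching cells of dimension
at least~$n$, so $X_i\to BU(n)$ is $n$-connected. Moreover,
$[X_0\cup -X_1]=\kappa(g)=0$. By (GR), with $P_0=\partial_+V_0$, the
manifolds $X_0$ and $X_1$ become equivalent relative to the boundary after
we glue on $K=K_0\cup\dots\cup K_{l-1}$ for some~$l$.

By the disc theorem we may assume that the diffeomorphism in this
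equivalence is the identity on~$D^{2n}$. The homotopy of almost complex
structures restricts to a loop on~$D^{2n}$. This loop can be made constant,
because $SO(2n)/U(n)$ is simply connected.

By~(E), the cobordism $V_0\cup K$ carries a Weinstein structure $V$ with
negative end~$Z$, in the given formal class. Then $VW_0$ and $VW_1$ are
formally equivalent Weinstein cobordisms. Proposition~\ref{prop:formal}
gives $VW_0=VW_1$, so $g=1$.

(iii) For surjectivity, let $m\in\Omega^U_{2n}$. Apply (i) to $Z=S$ and
(GR) to $X=D^{2n}\cup V_0$. We find $l$ and $X_0,X_1\in\mathcal N_l$ with
$[X_0\cup-X_1]=m$. Their common boundary $P_l$ is the positive end of
$V_0\cup K_0\cup\dots\cup K_{l-1}$, so $P_l\to BU(n)$ is $(n-1)$-connected.
Hence the pairs $(X_i,P_l)$ are $(n-1)$-connected, and each $X_i$ has a
handle decomposition with handles of index at most~$n$~\cite{wall71}.

Remove a ball from $X_i$ and apply~(E). This gives Weinstein cobordisms
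$W_i$ from $S$ to $(P_l,\xi_i)$, and a path $\eta_t$ of almost contact
structures from $\xi_0$ to~$\xi_1$, such that $W_0$, the cylinder
of~$\eta_t$ and $-W_1$ glue up to a manifold in the class~$m$. As in the
proof of Proposition~\ref{prop:loop}, we may assume that $\eta_t$ is
constant on a Darboux ball~$j(B)$.

By the $h$-principle, the path $\eta_t^{\flat}$ is homotopic with fixed
endpoints to a path of contact structures. Let $\psi$ be the
contactomorphism of that path, and put
\[ g=W_1^{-1}\,c_j\,\psi\,c_j^{-1}\,W_0\in\G(S,S). \]
The almost complex cylinder of $\psi$ is equivalent to that
of~$\eta_t^{\flat}$. So the cobordism belonging to $c_j\psi c_j^{-1}$
agrees with the cylinder of $\eta_t$ outside~$j(B)$, and over $j(B)$ it is
the double of the trace of~$c$. This double is bordant to a product, whence
$\kappa(g)=m$. This completes the proof of~(a).

(iv) Choose $\beta_1,\dots,\beta_{p(n)}\in\G(S,S)$ whose images under
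$\kappa$ form a basis of~$\Omega^U_{2n}$. By
Proposition~\ref{prop:natural}, applied to the trivial patch with
$c=\beta_i$, a blow-up of type $\beta_i$ anywhere in a presentation $w$ of
$Y$ changes its arrow to $w\beta_i$. Given two presentations $w,w'$ of~$Y$,
we can therefore make $\kappa(w^{-1}w')$ vanish by blowing up one or the
other. They are then related by handle moves. Fewer than $p(n)$ elements
cannot generate~$\Omega^U_{2n}$, so fewer types do not suffice.
\end{proof}

\begin{rem}
A contactomorphism of $Y$ is induced by handle moves alone precisely when
the Chern numbers of its mapping torus vanish, with respect to the complex
structure $\xi\oplus\C$. For $Y=S$ this is always the case, since the only
possible Chern number is~$c_n$. So the number $p(n)$ in (b) remains optimal
if one forgets how the last manifold of a presentation is identified
with~$Y$.
\end{rem}

\begin{rem}
By (G3), every class in $\Omega^U_{2n}$ has the form $[X_0\cup-X_1]$ for two
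Weinstein fillings $X_0,X_1$ of a single contact manifold. Pairs of
fillings that represent a basis are the higher-dimensional counterparts of
the lantern and chain relations, and Theorem~\ref{thm:higher} says that any
such pairs complete the calculus. For $n\geq 3$ our proof gives their
existence only; we have not found explicit handle diagrams for them.
\end{rem}

\end{document}
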